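\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,url}
\setlist{noitemsep}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\diag}{diag}
\newcommand{\defgap}[4]{\par\medskip\noindent\fbox{\begin{minipage}{0.97\textwidth}
#1\\ \textbf{Input:} #2\\ \textbf{Yes:} #3\\ \textbf{No:} #4
\end{minipage}}\par\medskip}

\title{On the hardness of approximating\\ vertex separators and treewidth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

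\noindent\textbf{Abstract.}
We determine, up to a factor $(\log n)^{o(1)}$, how well one can approximate the number of vertices needed to cut an $n$-vertex graph into balanced parts. Unless NP has quasi-polynomial-time algorithms, for every $\eps>0$ no polynomial-time algorithm achieves the ratio $(\log n)^{1/2-\eps}$ for
\begin{itemize}
\item balanced vertex separators or vertex expansion, or for
\item treewidth, pathwidth, treedepth or vertex integrity.
\end{itemize}
For separators, vertex expansion and treewidth, the exponent matches the $O(\sqrt{\log n})$ algorithms of Feige, Hajiaghayi and Lee. The strongest earlier hardness result for treewidth excluded constant ratios.

\section{Introduction}

We consider the task of splitting a graph by deleting few vertices, in two forms:
\begin{enumerate}
\item split it once into parts of comparable size (\emph{balanced separators}), or
\item keep splitting it until only small pieces remain (\emph{treewidth} and its relatives).
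\end{enumerate}
Our question is which approximation ratio polynomial time allows.

\paragraph{Vertex cuts.}
\textsc{Cutting $k$ Vertices} asks for a set $X$ of $k$ vertices with $|N(X)|\le t$. Marx~\cite{Marx} proved it W[1]-hard with parameter $k+t$. Fomin, Golovach and Korhonen~\cite{FGK} classified the variants with $|X|\le k$, and found that one terminal vertex is enough to make the problem W[1]-hard with parameter $t$. Exact solutions thus being out of reach, it is natural to relax both the size of $X$ and the size of the cut.

For balanced cuts, Leighton and Rao~\cite{LR} obtained the ratio $O(\log n)$ in this relaxed sense, and Bodlaender et al.~\cite{BGHK} derived the same ratio for treewidth. Building on Arora, Rao and Vazirani~\cite{ARV}, Feige, Hajiaghayi and Lee~\cite{FHL} improved both to $O(\sqrt{\log n})$. Their ratio for graphs of treewidth $w$ is in fact $O(\sqrt{\log w})$.

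Lower bounds have stayed far behind. Under the Small-Set Expansion Hypothesis, no constant ratio is possible for treewidth~\cite{WAPL} or vertex expansion~\cite{LRV}. Under $\mathrm{P}\ne\mathrm{NP}$, Bonnet first excluded the ratio $1.00005$ for treewidth~\cite{Bon25}. He recently excluded every constant~\cite{Bon26}, using a hardness result of OpenAI for uniform sparsest cut~\cite{OAI}. We close the remaining gap in the exponent by means of the following promise problem. A set $S$ is a \emph{balanced separator} of an $n$-vertex graph $G$ if all components of $G-S$ have at most $2n/3$ vertices.

\defgap{\textsc{Gap Separator}$(\eps)$}{A graph $G$ on $n$ vertices.}
{There is a set $S$ such that $S$ and every component of $G-S$ have at most $n/(\log n)^{1-\eps}$ vertices.}
{Every balanced separator has at least $n/(\log n)^{1/2+\eps}$ vertices.}

\begin{theorem}\label{thm:main}
For every $0<\eps<1/4$, \textsc{Gap Separator}$(\eps)$ is NP-hard under deterministic quasi-polynomial-time reductions.
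\end{theorem}

Table~\ref{tab} lists the tight consequences. They assume $\mathrm{NP}\not\subseteq\mathrm{DTIME}(2^{(\log n)^{O(1)}})$, which is stronger than $\mathrm P\neq\mathrm{NP}$ and follows from the Exponential Time Hypothesis.

\begin{table}[t]
\centering
\begin{tabular}{l|c|c}
Problem & Algorithm & Hardness\\ \hline
Balanced separator (relaxed balance) & $O(\sqrt{\log n})$, \cite{FHL} & $(\log n)^{1/2-\eps}$, Thm~\ref{thm:apx}\\
Vertex expansion & $O(\sqrt{\log n})$, \cite{FHL} & $(\log n)^{1/2-\eps}$, Thm~\ref{thm:apx}\\
Treewidth & $O(\sqrt{\log n})$, \cite{FHL} & $(\log n)^{1/2-\eps}$, Thm~\ref{thm:apx}
\end{tabular}
\caption{Approximability of vertex cut problems.}\label{tab}
\end{table}

The proof passes through the problem of cutting \emph{a few} vertices from one side of a bipartite graph. In our no-instances, every set of density $x$ has a neighborhood of density at least $c\sqrt x$. The square root serves two purposes. First, bounds of this form multiply under graph products, so a tiny gap can be amplified. Second, the square root is the quantity that appears in an isoperimetric inequality for symmetric functions. We apply this inequality twice: to obtain yes-instances with a set that hardly expands, and then to turn this small set into a balanced cut. The final graph is built on multisets of $T$ vertices. Its separators have density about $1/T$ in one case and about $1/\sqrt T$ in the other, and $T$ is close to $\log n$.

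Several ingredients have earlier sources. Passing to unordered tuples to make a small set balanced is an idea of Raghavendra, Steurer and Tulsiani~\cite{RST}, and our inequality is in the spirit of Talagrand's~\cite{Tal}. Khot and Saket~\cite{KS} studied the hardness of bipartite expansion using Khot's quasi-random PCP~\cite{Khot}. Our initial gap is a weak form of that PCP. The constructions in~\cite{Khot,HS} have more than quasi-polynomial size, so we give our own. It uses the fact that minors are affine along rank-one directions, which Mao~\cite{Mao} exploited to construct high-dimensional expanders. Apart from textbook facts, the proof relies only on the low-degree test of Friedl and Sudan~\cite{FS}. In particular, it does not use~\cite{Bon26,OAI}.

\paragraph{Edge cuts.}
Our graphs have large degrees, and the argument depends on one deleted vertex destroying many edges. It does not improve the constant-factor hardness of uniform sparsest cut or minimum edge bisection~\cite{Bon26,OAI}.

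\section{Basic definitions and preliminaries}

\paragraph{Graph theory.}
Graphs are finite, simple and undirected. We write $N(X)$ for the set of vertices outside $X$ with a neighbor in $X$. The \emph{vertex expansion} of an $n$-vertex graph is the minimum of $|N(X)|/|X|$ over $0<|X|\le n/2$. The \emph{vertex integrity} $\mathrm{vi}(G)$ is the minimum over $S$ of $|S|$ plus the order of a largest component of $G-S$. Let $\mathrm{sep}(G)$ be the least size of a balanced separator. For treewidth, pathwidth and treedepth we need only the standard inequalities (see~\cite{BGHK} for the first three)
\begin{equation}\label{eq:chain}
\mathrm{sep}(G)\le \mathrm{tw}(G)+1\le \mathrm{pw}(G)+1\le \mathrm{td}(G)\le \mathrm{vi}(G).
\end{equation}

\paragraph{Reductions and probability.}
A promise problem is \emph{quasi-NP-hard} if \textsc{3-Coloring} has a deterministic quasi-polynomial-time many-one reduction to it. Logarithms are binary. Random choices are uniform and independent unless we say otherwise, and $\mu(A)$ is the density of a set $A$ in its ground set.

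\paragraph{Bipartite graphs.}
A bipartite graph $B$ has a left side $I$ and a right side $J$, and densities are measured within a side. We call $B$ \emph{$c$-expanding} if
\[\mu(N(A))\ge c\sqrt{\mu(A)}\qquad\text{for all }A\subseteq I.\]

\defgap{\textsc{Gap Cut}$(\delta,\beta,c)$}{A bipartite graph $B$ with sides $I$ and $J$.}
{Some $A\subseteq I$ has $\mu(A)\ge\delta$ and $\mu(N(A))\le\beta$.}
{$B$ is $c$-expanding.}

We always have $|I|\ge1/\delta$, so by shrinking $A$ we may assume $\mu(A)\le2\delta$ in a yes-instance. We sometimes put rational probability measures on the sides. Replacing each vertex by a proportional number of twins makes the measures uniform and preserves both cases.

The \emph{product} $B_1\otimes B_2$ has sides $I_1\times I_2$ and $J_1\times J_2$. Two pairs are adjacent if they are adjacent in both coordinates.

\begin{lemma}\label{lem:product}
If $B_1$ is $c_1$-expanding and $B_2$ is $c_2$-expanding, then $B_1\otimes B_2$ is $c_1c_2$-expanding. Hence taking the $t$-th power reduces \textsc{Gap Cut}$(\delta,\beta,c)$ to \textsc{Gap Cut}$(\delta^t,\beta^t,c^t)$.
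\end{lemma}

\begin{proof}
Let $f\colon I_1\to[0,\infty)$ and $I_x=\{i: f(i)>x\}$. With $\max\emptyset=0$, the triangle inequality in $L_2(\mu)$ gives
\[\E_{j\in J_1}\max_{i\in N(j)}f(i)=\int_0^\infty\mu(N(I_x))\,dx\ge c_1\int_0^\infty\|1_{I_x}\|_2\,dx\ge c_1\|f\|_2 .\]
Given $A\subseteq I_1\times I_2$, let $A_i\subseteq I_2$ be its slice at $i$, and put $f(i)=\sqrt{\mu(A_i)}$. The slice of $N(A)$ at $j\in J_1$ contains $N(A_i)$ for every $i\in N(j)$. Thus
\[\mu(N(A))\ge c_2\E_j\max_{i\in N(j)}f(i)\ge c_1c_2\|f\|_2=c_1c_2\sqrt{\mu(A)}.\]
For yes-instances, use $N(A^t)=N(A)^t$.
\end{proof}

\paragraph{Symmetric functions.}
A function on $I^T$ is \emph{symmetric} if permuting the coordinates does not change it.

\begin{lemma}\label{lem:iso}
Let $F\colon I^T\to\{0,1\}$ be symmetric with variance $v$. For $\omega\in I^{T-1}$, let $\sigma(\omega)$ be the standard deviation of $F(\omega,i)$ over $i\in I$. Then $\E\sigma\ge v^{3/2}/\sqrt T$.
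\end{lemma}

\begin{proof}
Assume $v>0$. Expose $\omega_1,\dots,\omega_T$ in order, and consider the martingales
\[M_l=\E[F\mid\omega_{\le l}]\quad(0\le l\le T),\qquad Y_l=\E[\sigma\mid\omega_{\le l}]\quad(0\le l<T).\]
By symmetry, $M_{l+1}=\E_{\omega'}F(\omega_{\le l},\omega',\omega_{l+1})$, where $\omega'\in I^{T-1-l}$. Standard deviation is a seminorm, so the standard deviation of $M_{l+1}$ given $\omega_{\le l}$ is at most $\E_{\omega'}\sigma(\omega_{\le l},\omega')=Y_l$.

Put $\lambda=\sqrt{v/(2T)}$. Let $\tau$ be the first $l$ with $Y_l>\lambda$, or $T$ if there is none. Doob's maximal inequality gives $\Pr[\tau<T]\le\E\sigma/\lambda$. Each step before time $\tau$ has conditional variance at most $\lambda^2$, and a Boolean variable has variance at most $1/4$. Therefore
\[v=\E(M_\tau-M_0)^2+\E(M_T-M_\tau)^2\le T\lambda^2+\tfrac14\Pr[\tau<T]\le\frac v2+\frac{\E\sigma}{4\lambda}.\]
This yields $\E\sigma\ge2v\lambda\ge v^{3/2}/\sqrt T$.
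\end{proof}

\paragraph{Polynomials.}
Let $\F$ be a field with $q$ elements. By the Schwartz--Zippel lemma, a nonzero polynomial of total degree $d$ vanishes on at most a $d/q$ fraction of the points. The degree of a polynomial map is the largest total degree of its coordinates.

\begin{lemma}[\cite{FS}]\label{lem:ldt}
There is a constant $C$ such that the following holds when $d\ge1$, $q\ge Cd$ and $\eta\le1/100$. Let $F\colon\F^a\to\F^b$, and for $u,u'\in\F^a$ let $P_{u,u'}\colon\F\to\F^b$ have degree at most $d$. If
\[\Pr_{u,u',\tau}[P_{u,u'}(\tau)\ne F(u+\tau u')]\le\eta,\]
then $F$ differs from some map $F^*$ of degree at most $d$ on at most a $4\eta$ fraction of $\F^a$.
\end{lemma}

Friedl and Sudan prove this for $b=1$, with $2\eta$ in place of $4\eta$. The general case follows, taking $C\ge2$. For each $\theta\in\F^b$, the function $\langle\theta,F\rangle$ is $2\eta$-close to a polynomial of degree at most $d$. Since $6\eta<1-d/q$, this polynomial is unique and linear in $\theta$, so it has the form $\langle\theta,F^*\rangle$. Averaging over $\theta$ gives $(1-1/q)\Pr[F\ne F^*]\le2\eta$.

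\section{Cutting a few vertices from a bipartite graph}

Here we prove that it is hard to tell whether some small set grows by only a constant factor, or every set grows almost to the square root of its density.

\begin{theorem}\label{thm:bip}
Let $\gamma\le2^{-11}$ be a fixed power of two. Then \textsc{Gap Cut}$(\gamma/2,6\gamma,1/4)$ is quasi-NP-hard.
\end{theorem}

We first establish some constant gap (Lemma~\ref{lem:first}), and then amplify it. Let $H$ be an instance of \textsc{3-Coloring}. After adding isolated vertices, its vertex set is $\{0,1\}^m$ with $m$ large. Let $\F$ have $q=2^\ell$ elements, where $m^2\le q<2m^2$, and let $\Tr\colon\F\to\F_2$ be the trace. All objects below can be listed by brute force in time $2^{m^{O(1)}}$, and the probabilities in each distribution have a common denominator of this size. Terms $o(1)$ depend only on $m$.

\paragraph{Encoding a coloring by determinants.}
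We use vanishing certificates as in~\cite{BS,ABSSW}, with determinants in place of the usual interpolation polynomials. Let $X$ and $Y$ be $m\times m$ matrices of variables. By a \emph{minor} we mean a minor of $X+C$ or $Y+C$ for a constant matrix $C$; the empty minor is $1$. Let $\mathcal R$ be the $\F$-span of the products of at most five minors. Its members have degree at most $d=5m$. For $a\in\{0,1\}^m$ define
\[\Delta_a(X)=\det\bigl(X+\diag(1+a_1,\dots,1+a_m)\bigr),\qquad \Gamma(X,Y)=\sum_{(a,b)}\Delta_a(X)\Delta_b(Y),\]
where the sum is over ordered pairs of adjacent vertices of $H$. For $b\in\{0,1\}^m$, the value $\Delta_a(\diag b)$ is $1$ if $a=b$ and $0$ otherwise. Let $Z_{ij}(X)=X_{ij}$ for $i\ne j$, and $Z_{ii}(X)=X_{ii}^2+X_{ii}$. These polynomials vanish at every such $\diag b$.

A \emph{certificate} is a map $F(X,Y)$ with coordinates $f_\alpha,f'_\alpha,K_{\alpha ij},K'_{\alpha ij}$, for $\alpha\le3$ and $i,j\le m$, that satisfies for all $\alpha$ and all matrices $X,Y,Y'$ over $\F$
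\begin{gather}
f_1+f_2+f_3=1,\qquad \Gamma f_\alpha f'_\alpha=\sum_{i,j}\bigl(Z_{ij}(X)K_{\alpha ij}+Z_{ij}(Y)K'_{\alpha ij}\bigr),\label{eq:cert1}\\
f_\alpha(X,Y)=f'_\alpha(Y',X).\label{eq:cert2}
\end{gather}

\begin{lemma}\label{lem:cert}
If a certificate exists, then $H$ is $3$-colorable. If $H$ is $3$-colorable, then there is a certificate with all coordinates in $\mathcal R$.
\end{lemma}

\begin{proof}
In a certificate, \eqref{eq:cert2} gives functions $\phi_\alpha$ with $f_\alpha(X,Y)=\phi_\alpha(X)$ and $f'_\alpha(X,Y)=\phi_\alpha(Y)$. These sum to $1$, so we can give each vertex $a$ a color $\alpha$ with $\phi_\alpha(\diag a)\ne0$. For an edge $ab$, evaluating \eqref{eq:cert1} at $(\diag a,\diag b)$ gives $\phi_\alpha(\diag a)\phi_\alpha(\diag b)=0$. The coloring is therefore proper.

Conversely, given a proper coloring, let $\phi_\alpha$ be the sum of $\Delta_a$ over the vertices $a$ of color $\alpha$. Set $f_\alpha=\phi_\alpha(X)$ and $f'_\alpha=\phi_\alpha(Y)$. The polynomial $\det(X+\diag y)$ is multilinear in $y$, and the coefficient of $y_1\cdots y_m$ is $1$. In characteristic two, summing over $y\in\{0,1\}^m$ removes all other monomials. Hence $f_1+f_2+f_3=\sum_a\Delta_a=1$.

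Suppose $a_i\ne a'_i$. Let $C_j$ and $C'_j$ be the cofactors along row $i$ in $\Delta_a$ and $\Delta_{a'}$. Expanding along this row gives
\[\Delta_a\Delta_{a'}=Z_{ii}C_iC'_i+\sum_{j\ne i}Z_{ij}\bigl(C_j\Delta_{a'}+(X_{ii}+1+a_i)C_iC'_j\bigr).\]
Each coefficient of a $Z_{ij}$ is a sum of products of at most three minors. Now $\Gamma f_\alpha f'_\alpha$ is a sum of terms $\Delta_a(X)\Delta_{a'}(X)\Delta_b(Y)\Delta_{b'}(Y)$, where $ab$ is an edge and $a',b'$ both have color $\alpha$. So $a\ne a'$ or $b\ne b'$. Applying the expansion to such a pair in every term yields $K_{\alpha ij},K'_{\alpha ij}\in\mathcal R$.
\end{proof}

\paragraph{Local constraints.}
Let $U$ be the space of pairs of $m\times m$ matrices over $\F$, and let $W=U\times U$. A \emph{labeling} $\pi$ assigns to each $z=(u,u')\in W$ a univariate polynomial map of degree at most $d$, intended to be $\tau\mapsto F(u+\tau u')$. We identify $\pi(z)$ with its coefficient vector in $\F^L$, where $L=(d+1)(6+6m^2)$. A random \emph{constraint} is of one of three equally likely kinds, with all parameters random:
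\begin{enumerate}[label=(C\arabic*)]
\item $\pi(u,u')(\tau)=\pi(u+\tau u',u'')(0)$;
\item the vector $\pi(u,u')(0)$ satisfies the equations \eqref{eq:cert1} at the point $u$;
\item the $f$-coordinates of $\pi((X,Y),u')(0)$ equal the $f'$-coordinates of $\pi((Y',X),u'')(0)$.
\end{enumerate}
Each constraint has the form $\varphi(\pi(z))=\varphi'(\pi(z'))$, where $\varphi,\varphi'$ are polynomial maps on $\F^L$ of degree at most two. In (C2) we take $\varphi'=0$ and a random $z'$. Each of $z$ and $z'$ is uniform in $W$.

A \emph{direction} is an element $h\in W$ whose four matrices have rank at most one. In a random direction, each matrix is $xy^\top$ for independent random $x,y\in\F^m$. A labeling is \emph{smooth} if, for every $z\in W$ and every direction $h$, the map $s\mapsto\pi(z+sh)$ has degree at most $10$.

\begin{lemma}\label{lem:csp}
If $H$ is $3$-colorable, then some smooth labeling satisfies all constraints. Otherwise every labeling violates a random constraint with probability at least $1/300$.
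\end{lemma}

\begin{proof}
Take a certificate $F$ with coordinates in $\mathcal R$, and let $\pi(u,u')(\tau)=F(u+\tau u')$. All constraints hold. Replacing $(u,u')$ by $(u,u')+sh$ adds to each matrix of $u+\tau u'$ the product of $s$ and a matrix of rank at most two over $\F(\tau)$. Each minor thus has degree at most two in $s$, so $\pi$ is smooth.

Suppose now that $\pi$ violates each kind of constraint with probability at most $\eta=1/100$. Fix $u''$ for which (C1) fails with probability at most $\eta$, and put $F(u)=\pi(u,u'')(0)$. Let $F^*$ be given by Lemma~\ref{lem:ldt}, and let $\pi^*(u,u')(\tau)=F^*(u+\tau u')$. Then $\pi(z)(\tau)\ne\pi^*(z)(\tau)$ with probability at most $5\eta$. Distinct labels differ for at least half of all $\tau$, so $\pi(z)\ne\pi^*(z)$ with probability at most $10\eta$.

It follows that $\pi^*$ violates each of (C2) and (C3) with probability at most $21\eta<1/2$. For $F^*$, the equations \eqref{eq:cert1} and \eqref{eq:cert2} have degree at most $12m<q/2$, so they hold everywhere. By Lemma~\ref{lem:cert}, $H$ is $3$-colorable.
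\end{proof}

Smoothness is useful because lines in random directions sample $W$ well. For a nonzero matrix $M$ we have $\E_{x,y}(-1)^{\Tr(x^\top My)}=\Pr[My=0]\le1/q$. So for $s\ne s'$, every nontrivial additive character of $W$ has mean in $[0,1/q]$ at $(s-s')h$. For any $\psi\colon W\to[0,1]$, the covariance of $\psi(z+sh)$ and $\psi(z+s'h)$ is then at most $1/q$, by Fourier expansion. Including the case $s=s'$, we get
\begin{equation}\label{eq:mix}
\Var_{z,h}\Bigl(\E_{s\in\F}\psi(z+sh)\Bigr)\le2/q.
\end{equation}

\paragraph{Quadratic functions along a line.}
View $\F^L$ as a vector space over $\F_2$. Let $\Q$ be the space of functions $\F^L\to\F_2$ of degree at most two over $\F_2$, and let $\Q^*$ be its dual. Write $\ev_y\in\Q^*$ for evaluation at $y$. Let $\K$ be the $\F_2$-span of the maps $s\mapsto\ev_{P(s)}$, where $P\colon\F\to\F^L$ has degree at most $10$. A tuple of field elements is \emph{determining} if no nonzero $\xi\in\K$ vanishes on all of them.

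\begin{lemma}\label{lem:code}
A nonzero $\xi\in\K$ vanishes on at most a $20/\sqrt q$ fraction of $\F$. A random $121$-tuple is determining with probability $1-o(1)$.
\end{lemma}

\begin{proof}
Put $y_0=1$. The space $\Q$ is spanned by the functions
\[\Tr\bigl(\theta y_ay_b^{2^j}\bigr),\qquad\theta\in\F,\quad 0\le a,b\le L,\quad 0\le j\le\ell/2.\]
To see this, expand a product of two traces. A term with $j>\ell/2$ is brought into range by raising its argument to the power $2^{\ell-j}$, which preserves the trace.

Write $\xi(s)=\sum_P\ev_{P(s)}$, and let $P_0=1$. Then $\xi(s)=0$ exactly when all the polynomials $\sum_PP_aP_b^{2^j}$ vanish at $s$. These lie in the spaces
\[\K_j=\operatorname{span}_\F\{s^{e+2^je'}: 0\le e,e'\le10\},\]
which have dimension at most $121$ and degree at most $20\sqrt q$. This proves the first claim.

Choose the $121$ points one at a time. Consider the subspace of $\K_j$ vanishing at the points chosen so far. While it is nonzero, the next point lowers its dimension except with probability $20/\sqrt q$. Summing over steps and over $j$, the failure probability is $O(\ell/\sqrt q)=o(1)$.
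\end{proof}

\paragraph{Three tests.}
Let $\Omega=W\times\Q$ and $r=122$. Each of the following tests chooses some elements of $\Omega$. For $S\subseteq\Omega$, let $\val_i(S)$ be the probability that all elements chosen by test $i$ belong to $S$.
\begin{enumerate}[itemsep=1ex]
\item Pick $z\in W$, a random direction $h$, and $s_1,\dots,s_{2r}\in\F$. Put $z_i=z+s_ih$. Pick $(t_1,\dots,t_{2r})\in\Q^{2r}$ uniformly subject to $\sum_i\xi(s_i)(t_i)=0$ for all $\xi\in\K$. Choose the $2r$ elements $(z_i,t_i)$.
\item Pick $(z,t)\in\Omega$ and two $\F_2$-affine functions $a,a'\colon\F^L\to\F_2$. Choose $(z,t)$ and $(z,t+aa')$.
\item Pick a random constraint $\varphi(\pi(z))=\varphi'(\pi(z'))$, a vector $\theta$ over $\F$ of matching length, a bit $b$, and $t,t'\in\Q$. Choose
\[(z,t),\quad(z,t+\Tr\langle\theta,\varphi\rangle+b),\quad(z',t'),\quad(z',t'+\Tr\langle\theta,\varphi'\rangle+b).\]
\end{enumerate}
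The perturbation by a product in test 2 is familiar from low-degree long codes~\cite{DG}. Let $w=34\cdot4^r+33$ and
\[\val(S)=\frac{34\cdot4^r\val_1(S)+32\val_2(S)+\val_3(S)}{w},\qquad a_0=\frac{68+12+1/8}{w},\qquad\eps_0=\frac1{5000w}.\]

\begin{lemma}\label{lem:tests}
If $H$ is $3$-colorable, then some $S$ has $\mu(S)=1/2$ and $\val(S)\ge a_0$. Otherwise every $S$ satisfies
\[\val(S)\le a_0-\eps_0+2r\,|\mu(S)-1/2|.\]
\end{lemma}

\begin{proof}
Call a nonzero $\Lambda\in\Q^*$ \emph{good} if the bilinear form $(a,a')\mapsto\Lambda(aa')$ has rank one. The products $aa'$ span $\Q$, so the rank is never zero. Every evaluation is good. Conversely, if $\Lambda$ is good, then by symmetry $\Lambda(aa')=\lambda(a)\lambda(a')$ for a nonzero linear $\lambda$. From $a^2=a\cdot1$ we get $\lambda(a)=\lambda(a)\lambda(1)$, and hence $\lambda(1)=1$. So $\lambda$, and with it $\Lambda$, is an evaluation. A form of rank $e$ vanishes with probability $(1+2^{-e})/2$. Consequently, for either value of a bit $b$,
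\begin{equation}\label{eq:rank}
\Pr_{t,a,a'}[\Lambda(t)=\Lambda(t+aa')=b]\quad\text{is $3/8$ if $\Lambda$ is good, and at most $5/16$ otherwise.}
\end{equation}

Suppose that $H$ is $3$-colorable. Take $\pi$ from Lemma~\ref{lem:csp}, and let $S=\{(z,t): t(\pi(z))=0\}$, a set of density $1/2$. In test 1, smoothness implies that the bits $t_i(\pi(z_i))$ sum to zero. Given $z$, $h$ and the $s_i$, they are thus uniform on a proper subspace of $\F_2^{2r}$, so $\val_1(S)\ge2\cdot4^{-r}$. By \eqref{eq:rank}, $\val_2(S)=3/8$. Test 3 succeeds with probability
\begin{equation}\label{eq:test3}
\tfrac14\Pr_{\theta,b}\bigl[\Tr\langle\theta,\varphi(\pi(z))\rangle=b=\Tr\langle\theta,\varphi'(\pi(z'))\rangle\bigr],
\end{equation}
which is $1/8$ for a satisfied constraint and $1/16$ for a violated one. Hence $\val(S)\ge a_0$.

Now suppose that $H$ is not $3$-colorable, and let $S$ be arbitrary. Let $g_z\colon\Q\to\{0,1\}$ be the indicator of its slice at $z$, with Fourier coefficients $\hat g_z(\Lambda)=\E_tg_z(t)(-1)^{\Lambda(t)}$. Choose an affine hyperplane $\{t:\Lambda_z(t)=b_z\}$, with $\Lambda_z\ne0$, nearest to this slice. Let $d_z\le1/2$ be the relative distance, and put $\bar d=\E d_z$. Then
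\begin{equation}\label{eq:fourier}
\sum_{\Lambda\ne0}\hat g_z(\Lambda)^2\le\frac14,\qquad\max_{\Lambda\ne0}\hat g_z(\Lambda)^2=\Bigl(\frac12-d_z\Bigr)^2\le\frac{1-2d_z}4.
\end{equation}

We begin with test 1. Call an $r$-tuple \emph{generic} if it is determining after the removal of any one entry. By Lemma~\ref{lem:code}, both halves of $(s_1,\dots,s_{2r})$ are generic with probability $1-o(1)$. In that case, Fourier expansion and $|xy|\le(x^2+y^2)/2$ give
\[\E_{t_1,\dots,t_{2r}}\prod_{i=1}^{2r}g_{z_i}(t_i)=\sum_{\xi\in\K}\prod_{i=1}^{2r}\hat g_{z_i}(\xi(s_i))\le\prod_{i=1}^{2r}\hat g_{z_i}(0)+\frac{\Psi+\Psi'}2,\]
where $\Psi=\sum_{\xi\ne0}\prod_{i\le r}\hat g_{z_i}(\xi(s_i))^2$, and $\Psi'$ is the same sum for the second half. By \eqref{eq:mix}, the product on the right has expectation $\mu(S)^{2r}+o(1)$.

Consider the terms of $\Psi$ in which every $\xi(s_i)$ is nonzero. The first $r-1$ values determine $\xi$, so by \eqref{eq:fourier} these terms sum to at most $4^{-r}(1-2d_{z_r})$.

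Next fix $i\le r$ and consider the terms with $\xi(s_i)=0$. Condition on $z$, $h$ and the other $r-1$ points, which we may assume to be determining. By Parseval's identity,
\[\sum_{\xi\ne0}\ \prod_{j\le r,\ j\ne i}\hat g_{z_j}(\xi(s_j))^2\le1.\]
Each $\xi$ in this sum vanishes at the independent point $s_i$ with probability at most $20/\sqrt q$. So these terms contribute $o(1)$ in expectation. The same bounds hold for $\Psi'$, and therefore
\begin{equation}\label{eq:val1}
\val_1(S)\le2\cdot4^{-r}(1-\bar d)+2r\,|\mu(S)-1/2|+o(1).
\end{equation}

In tests 2 and 3, each chosen element is uniform in $\Omega$. Replacing every slice by its nearest hyperplane thus changes their values by at most $2\bar d$ and $4\bar d$, respectively. Let $\nu$ be the fraction of $z$ for which $\Lambda_z$ is not good. Define $\pi(z)$ by $\Lambda_z=\ev_{\pi(z)}$ when $\Lambda_z$ is good, and arbitrarily otherwise. From \eqref{eq:rank}, \eqref{eq:test3} and Lemma~\ref{lem:csp},
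\[\val_2(S)\le\frac38-\frac\nu{16}+2\bar d,\qquad\val_3(S)\le\frac18-\frac1{4800}+2\nu+4\bar d.\]
Add these bounds and \eqref{eq:val1} with the weights defining $\val$. The terms in $\nu$ and $\bar d$ cancel, and the claim follows for large $m$.
\end{proof}

\paragraph{A first gap.}
Lemma~\ref{lem:tests} distinguishes the two cases only near density $1/2$. We now arrange that the other densities are worse.

\begin{lemma}\label{lem:first}
There are constants $\delta,\beta\in(0,1)$ and $c>0$ with $c\sqrt\delta>\beta$ such that \textsc{Gap Cut}$(\delta,\beta,c)$ is quasi-NP-hard.
\end{lemma}

\begin{proof}
Let $\rho=\eps_0/(2(2r+2)^2)$. The right side consists of $\Omega$, uniform with total measure $2/3$, and one vertex of measure $1/3$ adjacent to the entire left side. The left side has two parts. The first is a copy of $\Omega$ of total measure $1-\rho$, with each copy adjacent to its original. The second has total measure $\rho$ and consists of the outcomes of the tests, distributed as in $\val$. Each outcome is adjacent to the elements it chooses.

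In a yes-instance, take all left vertices whose neighbors in $\Omega$ lie in the set $S$ of Lemma~\ref{lem:tests}. This gives $\delta=(1-\rho)/2+\rho a_0$ and $\beta=2/3$.

In a no-instance, let $A\ne\emptyset$ be a set of left vertices, and let $N(A)\cap\Omega$ have density $1/2+y$ in $\Omega$. Then $\mu(N(A))=\beta(1+y)$. Put $\delta'=\delta-\rho\eps_0/2$, and note that $\delta'\ge1/4$ and $|2\delta'-(1-\rho)|\le2\rho$. By Lemma~\ref{lem:tests},
\begin{align*}
\mu(A)&\le\delta-\rho\eps_0+(1-\rho)y+2r\rho|y|\\
&\le\delta'+2\delta'y-\rho\eps_0/2+(2r+2)\rho|y|\\
&\le\delta'+2\delta'y+y^2/4\le\delta'(1+y)^2.
\end{align*}
The third inequality uses $(2r+2)\rho|y|\le(2r+2)^2\rho^2+y^2/4$. So we can take $c=\beta/\sqrt{\delta'}$.
\end{proof}

\paragraph{Amplification.}
Products make the ratio $c\sqrt\delta/\beta$ as large as we like, but they also make $\beta/\delta$ large. Our first use of Lemma~\ref{lem:iso} repairs this.

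\begin{proof}[Proof of Theorem~\ref{thm:bip}]
By Lemmas~\ref{lem:first} and~\ref{lem:product}, we may start from an instance $B$ of \textsc{Gap Cut}$(\delta,\beta,c)$, with constants satisfying
\[\delta,\beta\le\gamma,\qquad c\sqrt\delta/\beta\ge12/\gamma^4.\]
Let $T=\lceil\gamma/\delta\rceil$ and $s=\lfloor\gamma/\beta\rfloor$, so that $\gamma\le T\delta\le2\gamma$ and $\gamma/2\le s\beta\le\gamma$. We build a graph $B'$ with left side $I^T$ and right side $I^T\times J^s$. The \emph{pool} of a right vertex $(\omega,j_1,\dots,j_s)$ consists of the entries of $\omega$ together with $N(j_1)\cup\dots\cup N(j_s)$. The vertex is adjacent to every tuple whose entries all lie in its pool.

Suppose that $A$ witnesses a yes-instance, with $\delta\le\mu(A)\le2\delta$. Let $A'$ be the set of tuples with an entry in $A$. Then $\mu(A')\ge1-e^{-\gamma}\ge\gamma/2$. The pool of a neighbor of $A'$ meets $A$, so $\mu(N(A'))\le2T\delta+s\beta\le5\gamma$.

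Suppose instead that $B$ is $c$-expanding. We claim that every $A'\subseteq I^T$ with $\mu(A')\ge\gamma^2$ has $\mu(N(A'))\ge1/4$. For $Z\subseteq I$ and a tuple $\omega$ of any length, let $F_Z(\omega)\in\{0,1\}$ indicate that some member of $A'$ can be formed from elements of $Z$ and entries of $\omega$, with repetition allowed. Define
\[p(Z)=\E_{\omega\in I^T}F_Z(\omega),\qquad p^-(Z)=\E_{\omega\in I^{T-1}}F_Z(\omega).\]
Both are nondecreasing in $Z$, and $p(Z)\ge\mu(A')\ge\gamma^2$.

Assume that $p(Z)\le1/2$. Then $F_Z$ is a symmetric function on $I^T$ with variance at least $\gamma^2/2$; let $\sigma$ be as in Lemma~\ref{lem:iso}. Consider $\omega\in I^{T-1}$ with $\sigma(\omega)>0$. We have $F_Z(\omega)=0$, and the set $P=\{i:F_Z(\omega,i)=1\}$ satisfies $\sqrt{\mu(P)}\ge\sigma(\omega)$. A random $j\in J$ lies in $N(P)$ with probability at least $c\sigma(\omega)$, and then $F_{Z\cup N(j)}(\omega)=1$. By Lemma~\ref{lem:iso} and $T\le1/\delta$,
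\[\E_jp^-(Z\cup N(j))-p^-(Z)\ge c\E\sigma\ge c\gamma^3\sqrt\delta/3.\]

Pick $j_1,\dots,j_s$ at random, and let $Z_l=N(j_1)\cup\dots\cup N(j_l)$. If $p(Z_s)\le1/2$, then $p(Z_l)\le1/2$ for every $l$. Summing the expected increments of $p^-$ gives
\[1\ge s\cdot\frac{c\gamma^3\sqrt\delta}3\cdot\Pr[p(Z_s)\le1/2]\ge2\Pr[p(Z_s)\le1/2].\]
Hence $\mu(N(A'))=\E p(Z_s)\ge1/4$, as claimed.

Finally, scale the measure on the right side by $1-\gamma$, and add a right vertex of measure $\gamma$ adjacent to all left vertices. In a yes-instance, the neighborhood now has measure at most $6\gamma$. In a no-instance, the bound $1/4$ survives, and a nonempty set of density $x<\gamma^2$ has a neighborhood of measure at least $\gamma>\sqrt x$. The graph is therefore $1/4$-expanding. Since $T$ and $s$ are constants, its size is polynomial in that of $B$.
\end{proof}

\section{Hardness results}

We now turn the small set of Theorem~\ref{thm:bip} into a balanced cut, by splitting multisets according to whether they meet it. Several independent copies of this cut break the graph into small pieces, as treewidth requires.

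\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $\eta=\eps/4$, and fix $\gamma$ as in Theorem~\ref{thm:bip} with $(2/\gamma)^\eta\ge12$. Let $B_0$ be an instance of \textsc{Gap Cut}$(\gamma/2,6\gamma,1/4)$ with $n_0$ vertices, where $n_0$ is large. Let $t$ be the least integer with
\[T:=(2/\gamma)^t\ge(\log n_0)^{1/\eta}.\]
Let $B$ be the $t$-th power of $B_0$, with sides $I$ and $J$. Since $4^t\le12^t\le T^\eta$, Lemma~\ref{lem:product} shows that $B$ is an instance of \textsc{Gap Cut}$(1/T,\,T^{\eta-1},\,T^{-\eta})$ with the same answer.

Write $[\omega]$ for the multiset of entries of a tuple $\omega$, and let $\mathcal M$ be the set of multisets of size $T$ over $I$. For $(\omega,j)\in I^T\times J$ define
\[e(\omega,j)=\bigl\{[\omega_1,\dots,\omega_{T-1},i]: i\in\{\omega_T\}\cup N(j)\bigr\}\subseteq\mathcal M.\]
Let $D=10\log T$. The graph $G$ has vertex set $(I^T\times J)^D$. A vertex $((\omega^1,j^1),\dots,(\omega^D,j^D))$ has the \emph{box} $\prod_le(\omega^l,j^l)\subseteq\mathcal M^D$, which contains its \emph{center} $([\omega^1],\dots,[\omega^D])$. Two distinct vertices are adjacent if their boxes intersect.

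The number $n$ of vertices satisfies
\begin{equation}\label{eq:size}
T\le\log n\le D(T+1)\,t\log n_0\le T^{1+2\eta}.
\end{equation}
As $T=(\log n_0)^{O(1)}$, the construction takes quasi-polynomial time, and so does its composition with Theorem~\ref{thm:bip}.

Suppose that $B$ is a yes-instance. Take $A$ with $1/T\le\mu(A)\le2/T$ and $\mu(N(A))\le T^{\eta-1}$. Color a multiset $1$ if it meets $A$, and $0$ otherwise. For a random tuple, color $1$ has probability between $1-1/e$ and $1-(1-2/T)^T$. For large $T$, each color thus has probability at most $0.9$. Let $S$ consist of the vertices that have $\omega^l_T\in A$ or $j^l\in N(A)$ for some $l$. Then
\[|S|\le D\,(2/T+T^{\eta-1})\,n\le T^{2\eta-1}n.\]
For a vertex outside $S$, each set $e(\omega^l,j^l)$ is monochromatic. So the vector of the $D$ colors of the center is constant on each component of $G-S$. A component therefore has at most $0.9^Dn\le n/T$ vertices. By \eqref{eq:size}, $T^{1-2\eta}\ge(\log n)^{1-4\eta}$, and $G$ is a yes-instance.

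Suppose now that $B$ is $c$-expanding with $c=T^{-\eta}$, and let $S$ be a balanced separator of $G$. We may assume $|S|\le n/12$. The components of $G-S$ can be grouped into two sets $V_0,V_1$ of at least $n/4$ vertices each. Indeed, take for $V_1$ one component of order at least $n/4$ if there is one, and otherwise add components until this size is reached.

Define $F\colon\mathcal M^D\to\{0,1\}$ to be $1$ exactly on the union of the boxes of $V_1$. There are no edges between $V_0$ and $V_1$, so $F$ is $0$ on the boxes of $V_0$. Thus $S$ contains every vertex on whose box $F$ is not constant.

At the center of a random vertex, $F$ has mean in $[1/4,3/4]$, and hence variance at least $3/16$. By the Efron--Stein inequality, there is an index $l$ such that the variance $v$ of $F$ over $\omega^l$, with the other $D-1$ tuples fixed, satisfies $\E v\ge3/(16D)$. Fix these other tuples. Then $F$ is a symmetric function of $\omega=\omega^l\in I^T$; let $\sigma$ be as in Lemma~\ref{lem:iso}.

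Given $\omega_{<T}$, let $P\subseteq I$ be the set of last entries for which $F$ takes its less frequent value, with ties broken arbitrarily. Then $\sigma(\omega_{<T})^2\le\mu(P)\le1/2$. The events $\omega_T\notin P$ and $j^l\in N(P)$ are independent, with probabilities at least $1/2$ and $c\,\sigma(\omega_{<T})$. When both occur, $F$ takes both values on the box. Lemma~\ref{lem:iso} and Jensen's inequality now give
\[\frac{|S|}n\ge\frac c2\cdot\frac{\E v^{3/2}}{\sqrt T}\ge\frac{T^{-1/2-\eta}}2\Bigl(\frac3{16D}\Bigr)^{3/2}\ge T^{-1/2-2\eta}\ge(\log n)^{-1/2-\eps}.\]
So $G$ is a no-instance.
\end{proof}

It remains to read off the consequences for approximation algorithms.

\begin{theorem}\label{thm:apx}
Let $0<\eps<1/2$. Unless $\mathrm{NP}\subseteq\mathrm{DTIME}(2^{(\log n)^{O(1)}})$, no quasi-polynomial-time algorithm does any of the following with ratio $\alpha=(\log n)^{1/2-\eps}$:
\begin{enumerate}[label=(\alph*)]
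\item approximate the least size of a balanced separator, the treewidth, the pathwidth, the treedepth or the vertex integrity;
\item find a set $X$ with $n/3\le|X|\le2n/3$ such that $|N(X)|$ is at most $\alpha$ times the optimum of \textsc{Cutting $k$ Vertices} for $k=\lfloor n/2\rfloor$;
\item find a set $X$ with $0<|X|\le n/2$ such that $|N(X)|/|X|$ is at most $\alpha$ times the vertex expansion.
\end{enumerate}
\end{theorem}

\begin{proof}
Consider an instance of \textsc{Gap Separator}$(\eps/3)$, and put $w=n/(\log n)^{1-\eps/3}$. A yes-instance has $\mathrm{vi}(G)\le2w$, while a no-instance has $\mathrm{sep}(G)\ge\alpha w(\log n)^{\eps/3}$. Part (a) follows from \eqref{eq:chain}. For (b) and (c), it is enough to find a balanced separator of size $O(\alpha w)$ in every yes-instance.

Let $S$ witness a yes-instance. For every $R\subseteq V(G)$ with $|R|>2n/3$, the graph $G[R]$ has a set of exactly $\lfloor|R|/2\rfloor$ vertices with at most $2w$ neighbors. To obtain it, take whole components of $G[R]-S$ and part of one more.

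For (b), take $R=V(G)$. The algorithm returns $X$ with $|N(X)|\le2\alpha w$, and $N(X)$ is a balanced separator.

For (c), every such $G[R]$ has vertex expansion at most $7w/n$. Start with $R=V(G)$. While $|R|>2n/3$, run the algorithm on $G[R]$, and remove from $R$ the returned set $X$ and its neighbors in $G[R]$. The sets $X$ are disjoint, so the removed neighbors number at most $7\alpha w$ in total. They form a balanced separator, since each remaining component lies in one of the sets $X$ or in the final set $R$.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{ABSSW} P.~Amireddy, A.~R. Behera, S.~Srinivasan, M.~Sudan, and S.~V. Willumsgaard, \emph{Ideals, Macaulay bases, and PCPs}, arXiv:2511.03703.

\bibitem{ARV} S.~Arora, S.~Rao, and U.~Vazirani, \emph{Expander flows, geometric embeddings and graph partitioning}, J. ACM \textbf{56} (2009).

\bibitem{BS} E.~Ben-Sasson and M.~Sudan, \emph{Short PCPs with polylog query complexity}, SIAM J. Comput. \textbf{38} (2008).

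\bibitem{BGHK} H.~L. Bodlaender, J.~R. Gilbert, H.~Hafsteinsson, and T.~Kloks, \emph{Approximating treewidth, pathwidth, frontsize, and shortest elimination tree}, J. Algorithms \textbf{18} (1995).

\bibitem{Bon25} \'E.~Bonnet, \emph{Treewidth inapproximability and tight ETH lower bound}, STOC 2025.

\bibitem{Bon26} \'E.~Bonnet, \emph{Constant-factor hardness of treewidth and related parameters}, arXiv:2612.04558.

\bibitem{DG} I.~Dinur and V.~Guruswami, \emph{PCPs via low-degree long code and hardness for constrained hypergraph coloring}, FOCS 2013.

\bibitem{FHL} U.~Feige, M.~Hajiaghayi, and J.~R. Lee, \emph{Improved approximation algorithms for minimum weight vertex separators}, SIAM J. Comput. \textbf{38} (2008).

\bibitem{FGK} F.~V. Fomin, P.~A. Golovach, and J.~H. Korhonen, \emph{On the parameterized complexity of cutting a few vertices from a graph}, MFCS 2013.

\bibitem{FS} K.~Friedl and M.~Sudan, \emph{Some improvements to total degree tests}, ISTCS 1995; arXiv:1307.3975.

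\bibitem{HS} I.~M. Hair and A.~Sahai, \emph{Deterministic hardness of approximation for SVP in all finite $\ell_p$ norms}, arXiv:2604.01451.

\bibitem{Khot} S.~Khot, \emph{Ruling out PTAS for graph min-bisection, dense $k$-subgraph, and bipartite clique}, SIAM J. Comput. \textbf{36} (2006).

\bibitem{KS} S.~Khot and R.~Saket, \emph{Hardness of bipartite expansion}, ESA 2016.

\bibitem{LR} T.~Leighton and S.~Rao, \emph{Multicommodity max-flow min-cut theorems and their use in designing approximation algorithms}, J. ACM \textbf{46} (1999).

\bibitem{LRV} A.~Louis, P.~Raghavendra, and S.~Vempala, \emph{The complexity of approximating vertex expansion}, FOCS 2013.

\bibitem{Mao} S.~Mao, \emph{Abelian Cayley high-dimensional expanders with polylogarithmic degree}, arXiv:2609.08937.

\bibitem{Marx} D.~Marx, \emph{Parameterized graph separation problems}, Theoret. Comput. Sci. \textbf{351} (2006).

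\bibitem{OAI} OpenAI, \emph{Constant-factor hardness of uniform sparsest cut}, preprint, September 2026, \url{github.com/openai/math}.

\bibitem{RST} P.~Raghavendra, D.~Steurer, and M.~Tulsiani, \emph{Reductions between expansion problems}, CCC 2012.

\bibitem{Tal} M.~Talagrand, \emph{Isoperimetry, logarithmic Sobolev inequalities on the discrete cube, and Margulis' graph connectivity theorem}, Geom. Funct. Anal. \textbf{3} (1993).

\bibitem{WAPL} Y.~Wu, P.~Austrin, T.~Pitassi, and D.~Liu, \emph{Inapproximability of treewidth, one-shot pebbling, and related layout problems}, J. Artificial Intelligence Res. \textbf{49} (2014).

\end{thebibliography}
\end{document}
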